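# Large-data stationary solutions of the Boltzmann equation without velocity truncation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct stationary renormalized solutions of the Boltzmann equation for hard spheres and cutoff hard potentials in any bounded Lipschitz domain of dimension at most three. The Knudsen number, the size of the inflow and the variation of the wall temperature are arbitrary, and the collision kernel is not truncated at small velocities. We also treat Maxwell's impermeable wall between plates, cylinders and spheres at arbitrary temperatures. The proof needs no bound on the mass or the entropy of the gas. It rests on a new inequality that bounds the renormalized collision rate by the entropy production and the power $8/7$ of the smallest eigenvalue of the momentum flux tensor. Compensated integrability controls the power $3/2$.

## 1. The problem and the result

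Let $d\in\{1,2,3\}$ and let $\Omega\subset\mathbb R^d$ be a bounded Lipschitz domain with outward normal $\mathbf n$. For $d=1$, $\Omega$ is an interval and $dS$ is counting measure. We regard $\mathbb R^d$ as a subspace of $\mathbb R^3$ and write $\bar v$ for the projection of $v\in\mathbb R^3$ onto it. We study

$$v\cdot\nabla_x f=Q(f)=Q^+(f)-Q^-(f)\qquad\text{in }\Omega\times\mathbb R^3,\tag{1}$$

where

$$Q^+(h)=\iint \mathcal B\,h'h_*'\,dv_*d\sigma,\qquad Q^-(h)=h\,\nu(h),\qquad \nu(h)=\iint \mathcal B\,h_*\,dv_*d\sigma .$$

Here $d\sigma$ is the uniform probability on $S^2$, and $h_*,h',h_*'$ are the values of $h$ at $v_*$ and at

$$v',\,v_*'=\tfrac12(v+v_*)\pm\tfrac12|z|\sigma,\qquad z=v-v_*.$$

The kernel $\mathcal B$ is a measurable function of $|z|$ and $\sigma\cdot z/|z|$, with

$$c_0|z|^\gamma\le\mathcal B\le c_1|z|^\gamma,\qquad 0\le\gamma\le1,\quad 0<c_0\le c_1.\tag{2}$$

This class contains hard spheres, and the cutoff hard potentials and Maxwell molecules considered in [Ku]. The Knudsen number is absorbed in $\mathcal B$, so it is arbitrary.

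### 1.1 Previous results

*Perturbative regimes.* Steady states near a Maxwellian were constructed by Guiraud [Gu], Esposito–Guo–Kim–Marra [EGKM1] and Duan–Huang–Wang–Zhang [DHWZ]. For Maxwell's boundary condition, Kuo [Ku] treated the interval and the disc at large Knudsen number, and Medina [Me] treated bounded domains near the hydrodynamic regime. These works, like the recent [CZ], require a small variation of the wall temperature. Maslova [Ma] studied stationary problems at large Knudsen number.

*Large data.* Arkeryd and Nouri obtained $L^1$ solutions in geometries with one space variable: the slab [AN1] and coaxial cylinders [AN3]. In several space variables, the best result I know is their theorem [AN2] for given inflow, in which the collision operator is truncated at small velocities. They also treated the Povzner equation [AN4] and planar discrete velocity models [AN5].

For the untruncated equation, [EGKM2, §1.1] records that "even for fixed Knudsen numbers, the analog of DiPerna-Lions' renormalized solutions is not available for the steady case, due to lack of $L^1$ and entropy estimates." This paper constructs such solutions.

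### 1.2 Boundary conditions

Put $\Gamma_\pm=\{(x,v)\in\partial\Omega\times\mathbb R^3:\pm v\cdot\mathbf n>0\}$ and $d\mu=|v\cdot\mathbf n|\,dS\,dv$. Traces on $\Gamma_\pm$ are written $f_\pm$. The wall temperature is any measurable function with $0<T_*\le T(x)\le T^*<\infty$. Set

$$M(x,v)=\frac{e^{-|v|^2/2T(x)}}{2\pi T(x)^2},\qquad j_\varphi(x)=\int_{v\cdot\mathbf n>0}\varphi\,|v\cdot\mathbf n|\,dv .$$

The boundary condition is

$$f_-=g+\mathcal Rf_+,\qquad \mathcal R\varphi=a(x)\,\varphi\big(x,v-2(v\cdot\mathbf n)\mathbf n\big)+M(x,v)\,(Sj_\varphi)(x).\tag{3}$$

We consider two cases. In both, the coefficients are measurable and $\kappa>0$ is an arbitrary constant.

**(O) Open systems.** Here $Sj=bj$, where $a,b\ge0$ and $a+b\le1-\kappa$. The source $g\ge0$ satisfies

$$\int_{\Gamma_-}g\,(1+|v|^2+\log^+g)\,d\mu<\infty.\tag{4}$$

The case $a=b=0$ is the classical inflow problem. The general case includes a Maxwell wall with evaporation and condensation.

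**(C) Closed systems.** Here $g=0$ and $a=1-\alpha$, where $\kappa\le\alpha(x)\le1$, and

$$Sj(x)=\int_{\partial\Omega}p(x,y)\,\alpha(y)j(y)\,dS(y),\qquad 0\le p\in L^\infty,\quad\int_{\partial\Omega} p(x,y)\,dS(x)=1.$$

This is Maxwell's condition, except that a molecule accommodated at $y$ is re-emitted at $x$ with probability density $p(x,y)$. The range of $p$ may be arbitrarily short.

### 1.3 Statement

Write $B_R=\{|v|\le R\}$, $\langle v\rangle=(1+|v|^2)^{1/2}$ and $L^1_\gamma=L^1(\langle v\rangle^\gamma dv)$. For $h=h(v)\ge0$ define

$$\Delta=(hh_*-h'h'_*)\log\frac{hh_*}{h'h'_*},\qquad D(h)=\iiint\mathcal B\,\Delta\,dv\,dv_*d\sigma,\qquad \lambda(h)=\min_{\xi\in S^2}\int(v\cdot\xi)^2h\,dv .$$

The *chord* from $(y,v)\in\Gamma_-$ is $\{(y+t\bar v,v):0\le t\le\tau\}$, where $\tau$ is the first exit time from $\Omega$.

**Definition.** A measurable $f\ge0$ is a *solution* of (1) if:

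1. $f(x,\cdot)\in L^1_\gamma$ for a.e. $x$, and $Q^\pm(f)/(1+f)\in L^1(\Omega\times B_R)$ for every $R$;
2. on $\mu$-almost every closed chord, $Q^+(f)$ and $Q^-(f)$ are integrable, and $f$ is absolutely continuous with $df/dt=Q(f)$.

The traces $f_\pm$ are the values at the ends of the chords. By the chain rule,

$$v\cdot\nabla_x\log(1+f)=\frac{Q(f)}{1+f}$$

in distributions. So a solution is both mild and renormalized in the sense of DiPerna and Lions [DL].

**Theorem 1.** *Assume (2).*

*(i) In case (O), problem (1), (3) has a solution.*

*(ii) In case (C), for every $J>0$, problem (1), (3) has a solution with $\int_{\Gamma_+}f_+\,d\mu=J$.*

*In both cases*

$$\iint|\bar v|^2f\,dx\,dv+\int_\Omega\big(D(f)+\lambda(f)^{3/2}\big)dx+\sum_\pm\int_{\Gamma_\pm}\langle v\rangle^2f_\pm\,d\mu<\infty,\tag{5}$$

$$\int_{\Gamma_+}(1,v)f_+\,d\mu=\int_{\Gamma_-}(1,v)f_-\,d\mu,\qquad \int_{\Gamma_+}|v|^2f_+\,d\mu\le\int_{\Gamma_-}|v|^2f_-\,d\mu .\tag{6}$$

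**Corollary 2.** *Let $\Omega$ be an interval $(d=1)$ or $\{r_1<|x|<r_2\}$ with $r_1>0$ $(d=2,3)$. Give each of the two walls any constant temperature and any constant accommodation coefficient $\alpha\in(0,1]$. For every $J>0$, equation (1) has a solution with total outgoing flux $J$ that satisfies (5), (6) and Maxwell's exact condition*

$$f_-=(1-\alpha)f_+\big(x,v-2(v\cdot\mathbf n)\mathbf n\big)+\alpha Mj_{f_+}.$$

**What is not claimed.** The amount of gas is fixed by $g$ or $J$, and I do not prove that the total mass is finite. For $d=3$, the total energy is finite, the density is finite a.e., and the mass outside any neighbourhood of $v=0$ is finite. Maxwell's exact impermeable condition is not covered for nonsymmetric problems with $d\ge2$. No uniqueness or stability is asserted.

**Method.** The obstacle is a possible accumulation of very dense, cold gas, which the conservation laws do not control. Proposition 3, the main new ingredient, shows that such gas cannot make the renormalized collision terms concentrate. It is combined with Serre's inequality for the momentum flux. The limit is then identified separately at each point $x$, so no weak compactness in $L^1_{x,v}$ is needed.

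The use of entropy production in place of entropy goes back to Arkeryd and Nouri. Limits defined through truncations are used by Lions [Li] and Mischler [Mi].

## 2. Standard tools

**Collisions.** The map $(v,v_*,\sigma)\mapsto(v',v_*',z/|z|)$ is an involution that preserves the measure and $\mathcal B$. As in [DL], we use the elementary inequality

$$X\le KY+\frac{(X-Y)\log(X/Y)}{\log K},\qquad X,Y\ge0,\quad K>1.\tag{7}$$

**Chords.** By the area formula, almost every line in a given direction meets $\partial\Omega$ finitely many times, and transversally. Hence the chords cover $\Omega\times\mathbb R^3$ up to a null set, $dx\,dv=dt\,d\mu$, and the map from entry point to exit point preserves $\mu$. If $u$ and $v\cdot\nabla_xu$ belong to $L^1(\Omega\times B_R)$, then $u$ has a representative that is absolutely continuous on almost every closed chord with $|v|\le R$. Integration along chords gives Green's formula whenever the traces are integrable.

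**(A) Velocity averaging.** *Suppose $u_n\rightharpoonup u$ weak-∗ in $L^\infty(\Omega\times\mathbb R^3)$, and $v\cdot\nabla_xu_n$ is bounded in $L^1(\Omega\times B_R)$ for each $R$. Then, along a subsequence, $u_n(x,\cdot)\rightharpoonup u(x,\cdot)$ weak-∗ for a.e. $x$.*

To see this, cut off in $x$ and $v$, and write

$$u_n=s(s+v\cdot\nabla_x)^{-1}u_n+(s+v\cdot\nabla_x)^{-1}(v\cdot\nabla_xu_n).$$

For fixed $s>0$, the first term and its transport derivative are bounded in $L^2$. Its velocity averages are therefore bounded in $H^{1/2}$ by [GLPS]. The second term is $O(1/s)$ in $L^1$. Thus $\int u_n\psi\,dv$ converges strongly in $L^1(\Omega)$ for each $\psi\in C_c(\mathbb R^3)$. A diagonal argument over a countable family of $\psi$, dense in $L^1$, gives (A).

**(S) Compensated integrability** (Serre [Se, Theorem 2.3]). *Let $d\ge2$. Let $P\in L^1(\mathbb R^d)$ be a compactly supported field of symmetric positive semidefinite $d\times d$ matrices whose divergence is a finite measure. Then*

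$$\int(\det P)^{1/(d-1)}dx\le C_d\,\|\operatorname{Div}P\|_{\mathcal M}^{d/(d-1)}.$$

This form follows by applying the cited theorem to mollifications of $P$ on a large ball and using Fatou's lemma.

## 3. Collision estimates without a mass bound

In this section all functions depend on $v$ only.

**Proposition 3.** *Let $0\le h\in L^1(\mathbb R^3)$, with $D(h)$ and $\lambda(h)$ finite. Let $0\le u\le\min(h,1)$ and $m=\int u\,dv$. For all $K\ge2$ and $L>0$,*

$$\int u\,\nu(h)\,dv\le \frac{C\,D(h)}{\log K}+CK\,m^{\frac\gamma3+\frac2{21}}\,\lambda(h)^{8/7},\tag{8}$$

$$\iint_{|v-v_*|>L}u\,h_*\,|v-v_*|^\gamma\,dv\,dv_*\le\frac{C\,D(h)}{\log K}+CK\,L^{\gamma-\frac{16}7}\,m^{6/7}\,\lambda(h)^{8/7}.\tag{9}$$

*The constant $C$ depends only on $c_0,c_1$.*

*Proof.* Let $\xi$ attain the minimum in $\lambda(h)$. Fix $r\in2^{\mathbb Z}$ and put $r_i=r/(2\cdot16^i)$ for $0\le i\le3$. Tile $\mathbb R^3$ by cubes of diameter $r_3$. For one such cube $\mathcal C$, with centre $c$, set

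$$A_i=\{r_i\le|v-c|\le(3+i)r\}\quad(i=0,1,2),\qquad A_3=\{|v-c|\le6r,\ |v\cdot\xi|\ge r_3\},$$

$$\rho=\int_{\mathcal C}h,\qquad m_0=\int_{A_0}u,\qquad m_i=\int_{A_i}h\quad(i=1,2,3),$$

$$\delta=\frac1{\log K}\iiint_{v_*\in\mathcal C,\ r_3\le|v-v_*|\le6r}\Delta\,dv\,dv_*d\sigma .$$

Since $A_0\subset A_1\subset A_2$, we have $m_0\le m_1\le m_2$.

*One collision.* Let $i\le2$, $v\in A_i$ and $v_*\in\mathcal C$. Then

$$r_3\le r_i/2\le|v-v_*|\le(3+i)r+r_3/2\le 6r .$$

As $\sigma$ varies, each of $v'$ and $v_*'$ is uniformly distributed on the sphere with diameter $[v,v_*]$. This sphere lies within distance $(4+i)r$ of $c$. Its part outside $A_{i+1}$ therefore lies in a slab of width $2r_{i+1}$. By Archimedes' theorem, that part has probability at most

$$\frac{2r_{i+1}}{|v-v_*|}\le\frac14.$$

So both $v'$ and $v'_*$ lie in $A_{i+1}$ with probability at least $1/2$.

Apply (7) with $X=hh_*$ and $Y=h'h'_*$, and integrate over these collisions. After the collisional change of variables, the integral of $h'h'_*$ is at most $m_{i+1}^2$. Thus

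$$\tfrac12\rho\,m_i\le Km_{i+1}^2+\delta,\qquad i=0,1,2.$$

*Three collisions.* Suppose $\rho m_0>4\delta$. Then $\rho m_i>4\delta$, and hence $\rho m_i\le4Km_{i+1}^2$, for $i=0,1,2$. The numbers $y_i=4Km_i/\rho$ satisfy $y_i\le y_{i+1}^2$. Therefore $y_0\le y_3^8$, which says $\rho^7m_0\le(4K)^7m_3^8$. It follows that, whether or not $\rho m_0>4\delta$,

$$\rho\,m_0\le4\delta+4K\,m_0^{6/7}m_3^{8/7}.\tag{10}$$

*Summation.* We have $m_0\le C\min(r^3,m)$. The sets $A_3$ belonging to different cubes have bounded overlap, so

$$\sum_{\mathcal C}m_3^{8/7}\le\Big(\sum_{\mathcal C}m_3\Big)^{8/7}\le C\big(\lambda(h)/r^2\big)^{8/7}.$$

If $v_*\in\mathcal C$ and $r<|v-v_*|\le2r$, then $v\in A_0$. Multiplying (10) by $(2r)^\gamma$ and summing over the cubes gives

$$\iint_{r<|z|\le2r}u\,h_*|z|^\gamma\le\frac C{\log K}\iiint_{r_3\le|z|\le6r}\mathcal B\Delta+CK\,r^{\gamma-\frac{16}7}\min(r^3,m)^{6/7}\lambda(h)^{8/7}.$$

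The shells $\{r_3\le|z|\le6r\}$ have bounded overlap as $r$ runs over $2^{\mathbb Z}$. In the last term, the exponent of $r$ is $\gamma+\frac27>0$ when $r^3\le m$, and $\gamma-\frac{16}7<0$ when $r^3>m$. Summing over all $r$ gives (8). Summing over $r\ge L/2$ gives (9). ∎

**Lemma 4.** *Let $0\le h_n\in L^1_\gamma$, with $D(h_n)+\lambda(h_n)$ bounded. Suppose that $\liminf_n\int_{B_R}\min(h_n,1)\,dv>0$ for some $R$. Then $(h_n)$ is relatively weakly compact in $L^1_\gamma$.*

*Proof.* After discarding finitely many terms, there is $\delta>0$ such that $\int_{B_R}\min(h_n,1)\ge\delta$ and the set $E_n=B_R\cap\{h_n\ge\delta\}$ has measure at least $\delta$.

*Tightness.* Let $L\ge R+1$. If $|v|\le R$ and $|v_*|>2L$, then $|v-v_*|\ge|v_*|/2>L$. So (9), with $u=1_{B_R}\min(h_n,1)$, gives

$$\delta\int_{|v_*|>2L}\langle v_*\rangle^\gamma h_n(v_*)\,dv_*\le \frac C{\log K}+CKL^{\gamma-16/7}.$$

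The right side is small if we choose first $K$ and then $L$ large.

*Uniform integrability on $B_L$.* Let $\Sigma_n=B_{R+L}\cap\{h_n>t\}$, and let $\xi_n$ attain $\lambda(h_n)$. Separating the slab $|v\cdot\xi_n|<s$ gives

$$|\Sigma_n|\le C_{R,L}\,s+\frac{C}{ts^2}\qquad\text{for every }s>0.$$

Hence $|\Sigma_n|\to0$ as $t\to\infty$, uniformly in $n$.

For $v\in B_R$ and $v_*\in B_L$, the vectors $z,v',v'_*$ lie in $B_{R+L}$, and

$$v'-v_*=\tfrac12(z+|z|\sigma),\qquad v'_*-v_*=\tfrac12(z-|z|\sigma).$$

For fixed $\sigma$, these maps of $z$ have Jacobians $(1\pm\sigma\cdot z/|z|)/8$, which are nonzero a.e. So the images of $dz\,d\sigma$ on $B_{R+L}\times S^2$ are finite absolutely continuous measures, and they do not depend on $v_*$.

Choose $c>0$ with $|B_c|\le\delta/4$. For all large $t$, uniformly in $n$ and $v_*\in B_L$, it follows that the set

$$\{(v,\sigma)\in E_n\times S^2:\ |v-v_*|\ge c,\ v'\notin \Sigma_n,\ v'_*\notin \Sigma_n\}$$

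has measure at least $\delta/2$. Write $h=h_n$, and suppose that $h_*>t^3$ and $\delta t\ge2$. On this set $hh_*\ge\delta t\,h'h'_*$, so $\Delta\ge\frac12\delta h_*\log(\delta t)$. Integration gives

$$\int_{B_L\cap\{h_n>t^3\}}h_n\,dv\le\frac{C}{\log(\delta t)}.$$

The Dunford–Pettis theorem completes the proof. ∎

The next lemma is a form of Lions' compactness theorem for the gain term [Li]. Its Fourier proof follows Bouchut and Desvillettes [BD].

**Lemma 5.** *Let $0\le h_n\rightharpoonup h$ in $L^1_\gamma$. Then:*

- *$\nu(h_n)\to\nu(h)$ pointwise, and $\nu(h_n)\le C\langle v\rangle^\gamma$;*
- *$Q^+(h_n)\to Q^+(h)$ strongly in $L^1$;*
- *$D(h)\le\liminf D(h_n)$ and $\lambda(h)\le\liminf\lambda(h_n)$.*

*Proof.* The first assertion is immediate. By Dunford–Pettis, $h_n\otimes h_n\rightharpoonup h\otimes h$ in $L^1(\langle v\rangle^\gamma\langle v_*\rangle^\gamma dv\,dv_*)$. This gives $Q^+(h_n)\rightharpoonup Q^+(h)$. It also gives the assertion on $D$, because $(X-Y)\log(X/Y)$ is convex and lower semicontinuous. For $\lambda$, extract a convergent subsequence of minimizing directions and pass to the limit on each ball.

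It remains to show that $(Q^+(h_n))$ is relatively compact in $L^1$. The bilinear gain operator is bounded from $L^1_\gamma\times L^1_\gamma$ to $L^1$. Also, $1_{B_L}\min(h_n,L)$ approximates $h_n$ in $L^1_\gamma$ as $L\to\infty$, uniformly in $n$. We may thus assume $h_n\le L1_{B_L}$.

Put $\Psi_n(V,z)=h_n(V+z/2)\,h_n(V-z/2)$, and let $\widehat\Psi_n$ be its Fourier transform in $V$. Then

$$\widehat{Q^+(h_n)}(\zeta)=\int_{|z|\le2L}\widehat \Psi_n(\zeta,z)\,\Phi(z,\zeta)\,dz,\qquad\Phi(z,\zeta)=\int\mathcal B\,e^{-i|z|\sigma\cdot\zeta/2}d\sigma .$$

The function $\Phi$ is bounded for $|z|\le 2L$. For $z\ne0$ it tends to $0$ as $|\zeta|\to\infty$: this holds for smooth densities on $S^2$, and hence for integrable ones. So $\int_{|z|\le2L}|\Phi|^2dz\to0$.

Since $\Psi_n$ is bounded in $L^2$, Cauchy–Schwarz and Plancherel show that $Q^+(h_n)$ is bounded in $L^2$, with uniformly small high-frequency tails. These functions are supported in $B_{2L}$. They are therefore relatively compact in $L^2$ and in $L^1$. ∎

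## 4. Approximate solutions

Let $G(v)=e^{-|v|^2}$ and $n\ge4$. Define:

- in case (O), $\kappa_n=0$ and $g_n=g+G/n$;
- in case (C), $\kappa_n=(\log n)^{-1/2}$ and $g_n=\kappa_nJM/|\partial\Omega|+G/n$.

Put $\mathcal R_n=(1-\kappa_n)\mathcal R$. We solve

$$v\cdot\nabla_xf_n=Q(F_n)+\frac{G-f_n}n,\qquad F_n=\min(f_n,nG),\qquad f_{n,-}=g_n+\mathcal R_nf_{n,+}.\tag{11}$$

The collision kernel is unchanged, so Section 3 applies directly to $F_n(x,\cdot)$.

**Lemma 6.** *Problem (11) has a solution that is absolutely continuous on almost every chord. It and its traces are integrable with weight $\langle v\rangle^2$, and $f_n\ge c_nG/\langle v\rangle$ for some $c_n>0$.*

*Proof.* On each half-space, $M|v\cdot\mathbf n|\,dv$ is a probability measure with second moment $4T$. Hence, in $L^1(d\mu)$,

$$\|\mathcal R_n\varphi\|\le\vartheta\|\varphi\|,\qquad\big\||v|^2\mathcal R_n\varphi\big\|\le(1-\kappa)\big\||v|^2\varphi\big\|+4T^*\|\varphi\|.\tag{12}$$

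Here $\vartheta=1-\kappa$ in case (O), and $\vartheta=1-\kappa_n$ in case (C). For $A$ large, $\mathcal R_n$ is thus a strict contraction for the $L^1$ norm $\|\cdot\|_w$ with weight $w=A+|v|^2$.

Let $0\le U\le nG$. Then $\nu(U)\le Cn\langle v\rangle$ and $Q^+(U)\le Cn^2\langle v\rangle G$. Consider

$$v\cdot\nabla_xf+\frac fn+\nu(U)\min(f,nG)=Q^+(U)+\frac Gn.\tag{13}$$

On each chord this is an ODE with a Lipschitz, monotone nonlinearity. Every nonnegative inflow in $L^1(w\,d\mu)$ gives a unique nonnegative solution, with $\|f\|_w+\|f_+\|_w<\infty$. If $\tilde f$ solves (13) with $\tilde U$ in place of $U$, integrating the equation for $|f-\tilde f|$ gives

$$\|f_+-\tilde f_+\|_w+\tfrac1n\|f-\tilde f\|_w\le\|f_--\tilde f_-\|_w+e(U,\tilde U),$$

where

$$e(U,\tilde U)=\|Q^+(U)-Q^+(\tilde U)\|_w+n\|G(\nu(U)-\nu(\tilde U))\|_w.$$

By Banach's theorem, (13) has a unique nonnegative solution with $f_-=g_n+\mathcal R_nf_+$. Two such solutions satisfy $\|f-\tilde f\|_w\le n\,e(U,\tilde U)$.

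Set $\mathcal TU=\min(f,nG)$. By (13), $|v\cdot\nabla_x\mathcal TU|\le C_n\langle v\rangle G$, with $C_n$ independent of $U$. So $\mathcal T$ preserves

$$\mathcal K=\{U:\ 0\le U\le nG,\ \ |v\cdot\nabla_xU|\le C_n\langle v\rangle G\}.$$

This set is convex, and it is compact and metrizable in the weak topology of $L^2$.

Let $U_i\rightharpoonup U$ in $\mathcal K$. By (A), every subsequence has a further subsequence along which $U_i(x,\cdot)\rightharpoonup U(x,\cdot)$ in $L^1_\gamma$ for a.e. $x$. Lemma 5 and dominated convergence give $e(U_i,U)\to0$. Hence $\mathcal T$ is weakly continuous. The Schauder–Tychonoff theorem gives a fixed point, and with it a solution of (11).

Finally, $f_{n,-}\ge G/n$, and $df_n/dt\ge G/n-Cn\langle v\rangle f_n$ on chords. This gives the lower bound. ∎

From now on, $C$ does not depend on $n$.

**Lemma 7.** *The solutions of Lemma 6 satisfy*

$$\sum_\pm\int_{\Gamma_\pm}\langle v\rangle^2f_{n,\pm}\,d\mu+\frac1n\iint\langle v\rangle^2f_n\le C,\tag{14}$$

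$$\int_\Omega D(F_n)\,dx\le C,\qquad\frac1n\iint f_n\le\frac C{\log n},\tag{15}$$

$$\iint|\bar v|^2f_n+\int_\Omega\lambda(F_n)^{3/2}dx\le C.\tag{16}$$

*Moreover, $(f_{n,+})$ is relatively weakly compact in $L^1(\Gamma_+,\langle v\rangle d\mu)$.*

*Proof. Step 1: fluxes.* For $\phi=1,v,|v|^2$, integration of (11) gives

$$\int_{\Gamma_+}\phi f_{n,+}\,d\mu+\frac1n\iint\phi\,(f_n-G)=\int_{\Gamma_-}\phi f_{n,-}\,d\mu.\tag{17}$$

Let $J_n=\int f_{n,+}\,d\mu$ and take $\phi=1$. In case (O), we get $\kappa J_n+n^{-1}\iint f_n\le C$. In case (C), $\mathcal R$ preserves the total flux, so

$$\kappa_nJ_n+\frac1n\iint f_n=\kappa_nJ+O(1/n).\tag{18}$$

In both cases, $J_n$ and $n^{-1}\iint f_n$ are bounded. Taking $\phi=|v|^2$ and using (12) now gives (14).

*Step 2: entropy.* Define

$$\eta_n(s)=\int_1^s\log\min(t,n)\,dt,\qquad H_G(s)=G\,\eta_n(s/G),\qquad H_M(s)=M\,\eta_n(s/M).$$

These functions are convex and nonnegative, and $\eta_n(s)\le1+s\min(\log^+s,\log n)$. We have $H_G'(f_n)=\log(F_n/G)$, which is $O_n(\langle v\rangle)$ by Lemma 6. So we may multiply (11) by this function and symmetrize the collision term. This gives the following identity, in which all terms are finite:

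$$\int_{\Gamma_+}H_G(f_{n,+})\,d\mu+\frac14\int_\Omega D(F_n)\,dx+\frac1n\iint(f_n-G)\log\frac{F_n}G=\int_{\Gamma_-}H_G(f_{n,-})\,d\mu.\tag{19}$$

Each integrand on the left is nonnegative. We claim that

$$\int_{\Gamma_-}H_G(f_{n,-})\,d\mu\le C+(1-\kappa)\int_{\Gamma_+}H_G(f_{n,+})\,d\mu .\tag{20}$$

Consider case (O). Put $c=1-a-b\ge\kappa$ and $j=j_{f_{n,+}}$. By convexity,

$$H_G(f_{n,-})\le cH_G(g_n/c)+aH_G\big(f_{n,+}(x,v-2(v\cdot\mathbf n)\mathbf n)\big)+bH_G(Mj).$$

The first term has bounded integral by (4). The second integrates to $\int_{\Gamma_+}aH_G(f_{n,+})\,d\mu$. For the third we use Jensen's inequality, as in the Darrozès–Guiraud argument. At a.e. boundary point,

$$\int_{v\cdot\mathbf n<0}H_M(Mj)|v\cdot\mathbf n|\,dv=\eta_n(j)\le\int_{v\cdot\mathbf n>0}H_M(f_{n,+})|v\cdot\mathbf n|\,dv .$$

Since $|H_G'-H_M'|\le|\log(G/M)|\le C\langle v\rangle^2$, we have

$$|H_G(s)-H_M(s)|\le G+M+C\langle v\rangle^2s.$$

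By (14), the third term therefore has integral at most $C+\int_{\Gamma_+}bH_G(f_{n,+})\,d\mu$. This proves (20) in case (O).

In case (C), $Sj\le\|p\|_\infty J_n\le C$. So $f_{n,-}$ is the sum of a specular term with coefficient at most $1-\kappa$ and a source bounded by $C(M+G)$. The preceding argument applies with $b=0$, and (20) follows.

By (20), all three terms on the left of (19) are bounded. In particular $\int D(F_n)\,dx\le C$. On $\{f_n>\sqrt n\,G\}$ we have

$$(f_n-G)\log(F_n/G)\ge\tfrac14f_n\log n,$$

and elsewhere $f_n/n\le G/\sqrt n$. This proves (15).

For $s\ge t\ge4$ we have $\eta_n(s)\ge\frac s2\log\min(t/2,n)$. Since $G\le1$, it follows that

$$\int_{\{f_{n,+}>t\}}f_{n,+}\,d\mu\le \frac{C}{\log\min(t/2,n)}.$$

Any finite family of integrable functions is uniformly integrable, so the whole sequence $(f_{n,+})$ is uniformly integrable. Together with (14), this gives the stated weak compactness.

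*Step 3: momentum flux.* Let $P_n=1_\Omega\int\bar v\otimes\bar v\,f_n\,dv$. Multiply (11) by $X(x)\cdot\bar v$, where $X\in C^1(\mathbb R^d;\mathbb R^d)$. The collision term drops out, and Green's formula and (14) give

$$\Big|\int P_n:\nabla X\,dx\Big|\le C\sup_{\overline\Omega}|X|.$$

The choice $X=x$ bounds $\iint|\bar v|^2f_n$. The inequality also shows that $\|\operatorname{Div}P_n\|_{\mathcal M(\mathbb R^d)}\le C$.

Since $F_n\le f_n$, the number $\lambda(F_n)$ is at most the smallest eigenvalue of $P_n$. If $d=1$, then $\|P_n\|_\infty\le C$. If $d=2,3$, then (S) gives

$$\int_\Omega\lambda(F_n)^{d/(d-1)}dx\le\int(\det P_n)^{1/(d-1)}dx\le C.$$

As $d/(d-1)\ge3/2$, this proves (16). ∎

## 5. Proof of Theorem 1

We pass to subsequences without relabelling. Write

$$D_n(x)=D(F_n(x,\cdot)),\qquad \lambda_n(x)=\lambda(F_n(x,\cdot)),\qquad Z_n=D_n+\lambda_n^{3/2}.$$

By Lemma 7, $\int_\Omega Z_n\,dx\le C$.

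### Step 1. The truncated collision terms do not concentrate

For $k,R\ge1$ put

$$W_n(x)=\int_{B_R}1_{\{F_n\le2k\}}\,(Q^++Q^-)(F_n)\,dv,\qquad m_n(x)=\int_{B_R}\min(F_n,1)\,dv\le|B_R|.$$

The loss part of $W_n$ is at most $2k\int_{B_R}\min(F_n,1)\nu(F_n)\,dv$. By (7), the gain part is at most $K'$ times the loss part, plus $D_n/\log K'$. Choose $K'$ large, and then choose $K$ large in (8). For every $\varepsilon>0$ we obtain

$$W_n\le\varepsilon D_n+C_{\varepsilon,k}\,m_n^{\frac\gamma3+\frac2{21}}\lambda_n^{8/7}.\tag{21}$$

Because $8/7<3/2$, Hölder's inequality gives

$$\int_EW_n\,dx\le C\varepsilon+C_{\varepsilon,k,R}|E|^{5/21}\qquad\text{for measurable }E\subset\Omega.$$

Thus $(W_n)$ is bounded and uniformly integrable in $L^1(\Omega)$.

### Step 2. Definition of the limit

Fix a smooth nonincreasing function $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For integers $k\ge1$, put

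$$\chi_k(s)=\chi(s/k),\qquad\beta_k(s)=\int_0^s\chi_k(t)\,dt.$$

Then $\min(s,k)\le\beta_k(s)\le\min(s,2k)$ and $s\chi_k(s)\le\beta_k(s)$.

Let $\beta$ be any of the functions $\beta_k$, $\chi_k$, $s\chi_k(s)$. It is constant for $s\ge2k$. For large $n$ we have $nG\ge2k$ on $B_R$. On $\Omega\times B_R$ we then have $\beta(F_n)=\beta(f_n)$ and

$$v\cdot\nabla_x\beta(F_n)=\beta'(F_n)\Big[Q(F_n)+\frac{G-F_n}n\Big].\tag{22}$$

By Step 1, the right side is bounded in $L^1(\Omega\times B_R)$. By (A) and a diagonal argument, we may assume that for every $k$

$$\beta_k(F_n)\rightharpoonup u_k,\qquad\chi_k(F_n)\rightharpoonup\theta_k,\qquad F_n\chi_k(F_n)\rightharpoonup q_k.\tag{23}$$

These limits hold weak-∗ in $L^\infty_{x,v}$, and also weak-∗ in $L^\infty_v$ for a.e. fixed $x$. All three sequences of limits increase with $k$, and $q_k\le u_k$. Define

$$f=\lim_{k\to\infty}u_k .$$

By (16), $\iint|\bar v|^2f\le C$. Since $1-\chi_k(s)\le s/k$, we also have $\iint|\bar v|^2(1-\theta_k)\le C/k$. Finally, the inequality $\beta_l(s)-s\chi_k(s)\le2l(1-\chi_k(s))$ gives $u_l-q_k\le2l(1-\theta_k)$. Therefore

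$$\theta_k\uparrow1,\qquad q_k\uparrow f\qquad\text{a.e.}\tag{24}$$

### Step 3. The collision terms at a fixed point $x$

Fix $x$ at which (23) holds. Consider any subsequence, possibly depending on $x$, along which $Z_n(x)$ is bounded. We claim that $f(x,\cdot)\in L^1_\gamma$ and that, along this subsequence,

$$D(f)+\lambda(f)^{3/2}\le\liminf Z_n(x),\tag{25}$$

$$\begin{aligned}\int\psi\,\chi_k(F_n)Q^+(F_n)\,dv&\to\int\psi\,\theta_kQ^+(f)\,dv,\\ \int\psi\,\chi_k(F_n)Q^-(F_n)\,dv&\to\int\psi\,q_k\,\nu(f)\,dv\end{aligned}\tag{26}$$

for every $k$ and every bounded, compactly supported $\psi(v)$.

*Case 1: $u_1(x,\cdot)=0$.* Then $m_n(x)\to0$ for every $R$. Hence every $u_k(x,\cdot)$ vanishes, and $f(x,\cdot)=0$. By (21), $W_n(x)\to0$. So (25) and (26) hold.

*Case 2: $u_1(x,\cdot)\neq0$.* Since $\beta_1(s)\le2\min(s,1)$, we have $\liminf m_n(x)>0$ for some $R$. By Lemma 4, $F_n(x,\cdot)$ is relatively weakly compact in $L^1_\gamma$. In particular, $F_n-\beta_k(F_n)\to0$ in $L^1_\gamma$ as $k\to\infty$, uniformly in $n$. By (23), the only possible weak limit of $F_n(x,\cdot)$ is therefore $f(x,\cdot)$.

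Lemma 5 now gives (25). It also gives strong convergence of $Q^+(F_n)$ and $\nu(F_n)$ in $L^1_{\rm loc}(dv)$. Combined with (23), this proves (26).

### Step 4. Integration in $x$

By Fatou's lemma, $\liminf_nZ_n$ is integrable. For a.e. $x$, apply Step 3 along a subsequence that realizes this lower limit. We obtain $f(x,\cdot)\in L^1_\gamma$ for a.e. $x$, and

$$\int_\Omega\big(D(f)+\lambda(f)^{3/2}\big)dx\le C.$$

Apply (8) to $f(x,\cdot)$ with $u=1_{B_R}\min(f,1)$. This shows that $Q^-(f)/(1+f)\in L^1(\Omega\times B_R)$. By (7), the same holds for $Q^+(f)/(1+f)$. Part 1 of the Definition is proved.

Next, let $Y_n(x)$ be the difference between the two sides of either limit in (26), now along the whole sequence. By Step 3, $Y_n1_{\{Z_n\le\Lambda\}}\to0$ a.e., for each $\Lambda>0$. Also $|\{Z_n>\Lambda\}|\le C/\Lambda$. So $Y_n\to0$ in measure. By Step 1 and Vitali's theorem, both limits in (26) hold in $L^1(\Omega)$.

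### Step 5. Traces

By Lemma 7, we may assume $f_{n,+}\rightharpoonup\varphi_+$ in $L^1(\langle v\rangle d\mu)$. The operator $\mathcal R$ is linear and bounded for this norm, so

$$f_{n,-}\rightharpoonup\varphi_-=g+\mathcal R\varphi_+ .\tag{27}$$

We may also assume $\beta_k(f_{n,\pm})\rightharpoonup\varphi_{k,\pm}$ weak-∗ for every $k$. Uniform integrability gives $\varphi_{k,\pm}\uparrow\varphi_\pm$.

Take $\beta=\beta_k$ in (22), and write Green's formula with test function $\zeta(x)\psi(v)$, where $\zeta\in C^1(\mathbb R^d)$ and $\psi$ is as in (26). By Step 4 we may let $n\to\infty$:

$$\int_{\Gamma_+}\varphi_{k,+}\zeta\psi\,d\mu-\int_{\Gamma_-}\varphi_{k,-}\zeta\psi\,d\mu=\iint\psi\Big[u_k\,v\cdot\nabla_x\zeta+\zeta\big(\theta_kQ^+(f)-q_k\nu(f)\big)\Big].$$

Compactly supported $\zeta$ give

$$v\cdot\nabla_xu_k=\theta_kQ^+(f)-q_k\nu(f),\tag{28}$$

and both terms on the right lie in $L^1(\Omega\times B_R)$. General $\zeta$ then identify the traces of $u_k$ as $\varphi_{k,\pm}$.

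### Step 6. Removing the truncation

On almost every chord, equation (28) holds for all $k$, the limits (24) hold a.e., the end values $\varphi_\pm$ are finite, and

$$I=\int_0^\tau\frac{f\,\nu(f)}{1+f}\,dt<\infty.$$

Fix such a chord. Since $q_k\le u_k\le f$, equation (28) gives

$$\frac d{dt}\log(1+u_k)\ge-\frac{f\,\nu(f)}{1+f}.$$

Integrating from $t$ to the exit time yields $1+u_k(t)\le(1+\varphi_+)e^I$. So $f$ is bounded on the chord, and hence $f\nu(f)$ is integrable on it.

Now apply monotone convergence to each term of

$$u_k(t)+\int_0^tq_k\,\nu(f)\,ds=\varphi_{k,-}+\int_0^t\theta_kQ^+(f)\,ds .$$

We find that $Q^+(f)$ is integrable on the chord and that

$$f(t)=\varphi_-+\int_0^tQ(f)\,ds\quad(0\le t\le\tau),\qquad f(\tau)=\varphi_+ .$$

Thus $f$ is a solution with $f_\pm=\varphi_\pm$. By (27) it satisfies (3). The bounds (5) follow from Steps 2 and 4 and from (14).

### Step 7. Balance laws and normalization

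By (14), (15) and Cauchy–Schwarz, $n^{-1}\iint\langle v\rangle f_n\to0$. So (17) gives the equalities in (6). With $\phi=|v|^2$, it also gives

$$\int_{\Gamma_+}(1-a)|v|^2f_{n,+}\,d\mu\le\int_{\Gamma_-}|v|^2\big(g_n+M\,Sj_{f_{n,+}}\big)d\mu+O(1/n).$$

The right side converges and the left side is weakly lower semicontinuous. This proves the inequality in (6).

In case (C), (15) and (18) give $J_n=J+O((\log n)^{-1/2})$. Hence $\int f_+\,d\mu=J$, and Theorem 1 is proved. ∎

## 6. Proof of Corollary 2

Let $p(x,y)$ be the reciprocal of the measure of the wall containing $y$ when $x$ lies on the same wall, and $0$ otherwise. For $d=1$, case (C) is then exactly Maxwell's condition.

For $d=2,3$, the group $O(d)$ acts simultaneously on $x$ and $\bar v$, and it preserves all the data. In Lemma 6, restrict $\mathcal K$ to invariant functions. By uniqueness for (13), the map $\mathcal T$ preserves this closed convex subset. So the $f_n$ can be chosen invariant, and then $f_+$ is invariant. Hence $j_{f_+}$ is constant on each wall, and $Sj_{f_+}=\alpha j_{f_+}$. ∎
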